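\documentclass[10pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\C{{\mathcal C}}
\def\K{{\mathcal K}}
\def\n{{\mathfrak n}}
\def\eps{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\title[Random walks in subsemigroups of nilpotent groups]{Random walks in subsemigroups of nilpotent groups: harmonic functions and exact asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a centered random walk with bounded steps on a group of polynomial growth, killed at the time $\tau$ when it leaves an arbitrary generating subsemigroup. We prove that there is a unique normalized positive harmonic function $h$, and that $\P_x(\tau>n)/\P_e(\tau>n)$ converges to $h(x)$ at a polynomial rate, whether or not $\tau$ is integrable. For homogeneous cones and for pointed finitely generated semigroups in nilpotent groups, we obtain $\P_x(\tau>n)\sim\kappa h(x)n^{-\alpha/2}$, a conditional limit theorem and a local limit theorem. As an application, the first $n$ partial products of random elementary unitriangular $d\times d$ matrices are all totally nonnegative with probability asymptotic to $\kappa n^{-(d^3-d)/12}$.
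\end{abstract}
\maketitle

\section{Introduction}

The positive harmonic functions of a random walk on an abelian or nilpotent group are described by the theorems of Choquet--Deny and Margulis~\cite{Margulis}. Their proofs use translation invariance, which is lost when the walk is killed. A one-sided form of it survives if the killing occurs at the exit time $\tau$ from a subsemigroup $E$. Two questions then arise. Is the positive harmonic function unique? Do the ratios
\be\label{ratio}
\P_x(\tau>n)/\P_e(\tau>n),\qquad x\in E,
\ee
converge? The second question decides whether the walk can be conditioned to stay in $E$ forever.

Ignatiouk-Robert~\cite{IR} studied both questions on general countable groups, by means of a ladder height process and its renewal function $V$. She proved that \eqref{ratio} tends to $V(x)$ when $\E_e(\tau)=\infty$. When $\tau$ is integrable, $V$ is not harmonic and is only a lower bound for the limit points. Her uniqueness theorem requires $\E_e(\tau)=\infty$ together with a condition on hitting probabilities. That condition implies that the probability of passing from $x$ to its translate by $u\in E$ is bounded below uniformly in $x$, which already fails for non-central $u$ in the Heisenberg group.

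For cones in $\Z^d$ the integrable case is well understood. Denisov and Wachtel \cite{DW,DW2} found the asymptotics of $\P_x(\tau>n)$ and the conditional and local limit theorems. Uniqueness was proved by Bouaziz, Mustapha and Sifi~\cite{BMS}, Mustapha and Sifi~\cite{MS}, and Duraj, Raschel, Tarrago and Wachtel~\cite{DRTW}. The asymptotic results rest on estimates for the harmonic function of Brownian motion in the cone and for its derivatives. Outside the commutative setting, Gyrya and Saloff-Coste~\cite{GS} obtained uniqueness and two-sided bounds for symmetric diffusions in inner uniform domains, and Benoist~\cite{Benoist} studied walks on the Heisenberg group that only move forward in a semigroup. We know of no exact asymptotics for centered walks confined to non-commutative nilpotent semigroups.

In this paper both questions are answered for every generating subsemigroup of every group of polynomial growth (Theorem~\ref{th1}). The semigroup need not be finitely generated, and no regularity of its boundary is assumed. We then extend the three limit theorems of Denisov and Wachtel to nilpotent groups (Theorem~\ref{th2}). For totally nonnegative matrices we compute the exponents (Corollary~\ref{cor1}). Our walks are centered and have bounded steps. In contrast with~\cite{IR}, we do not treat heavy tails.

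The proofs have three ingredients.
\begin{itemize}
\item[--] A generating semigroup contains a ball of radius $r$ at distance $O(r)$ from the identity. This is a quantitative use of the semigroup identities of Malcev and Neumann--Taylor~\cite{NT}. It implies that boundary layers have small volume and that deep points are joined by wide corridors.
\item[--] The killed walk forgets its starting point at a polynomial rate. We combine a separation estimate in the spirit of Lawler~\cite{Lawler} with a contraction on a cone of almost positive measures. The cone is modelled on the proof of the boundary Harnack principle by De~Silva and Savin~\cite{DS}. For symmetric walks, the first ingredient also suggests a route to uniqueness through~\cite{GS}, which we do not use.
\item[--] The walk is compared with a hypoelliptic diffusion. Monotonicity under translations replaces all information on the behavior of this diffusion near the boundary.
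\end{itemize}

\section{Preliminaries}

Throughout, $\Gamma$ is an infinite finitely generated group of polynomial growth, $|x|$ is a word length, and $B(r)=\{x:|x|\le r\}$. Distances in $\Gamma$ are measured by $|x^{-1}y|$. The positive constants $c,C$ may change from line to line.

By Gromov's theorem~\cite{Gromov}, $\Gamma$ has a normal torsion-free nilpotent subgroup $\Gamma_0$ of finite index. It is a lattice in a simply connected nilpotent Lie group, which we identify with its Lie algebra $\n$ by the exponential map. Write $\n=V_1\oplus\dots\oplus V_s$, where $V_j\oplus\dots\oplus V_s$ is the $j$-th term of the lower central series. Let $x^{(j)}$ be the component of $x$ in $V_j$ and $\|\cdot\|$ a Euclidean norm making the $V_j$ orthogonal. Bass~\cite{Bass} and Guivarc'h~\cite{Guivarch} proved that, with $D=\sum_jj\dim V_j$,
\be\label{BG}
\#B(r)\asymp r^D\quad(r\ge1),\qquad |x|\asymp\max_j\|x^{(j)}\|^{1/j}\quad(x\in\Gamma_0).
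\ee
For $g,b\in\Gamma_0$, the component of $gbg^{-1}=e^{\operatorname{ad}g}b$ in $V_j$ has norm at most $C|b|(|b|+|g|)^{j-1}$. Hence, with $\theta=1/s$,
\be\label{conj}
|gbg^{-1}|\le C|b|^{\theta}(|b|+|g|)^{1-\theta},\qquad b\in\Gamma_0.
\ee
This extends to all $g\in\Gamma$, because $\Gamma_0$ has finite index.

Let $\delta_r$ multiply $V_j$ by $r^j$. The product $x\cdot_ry=\delta_{1/r}(\delta_rx\cdot\delta_ry)$ is a polynomial in $x$, $y$ and $1/r$. Its limit $x*y$ as $r\to\infty$ is a group law on $\n$ for which the $\delta_r$ are automorphisms. The group $(\n,*)$ is the asymptotic cone of Pansu~\cite{Pansu}.

A finitely supported probability measure $\mu$ on $\Gamma$ is \emph{centered} if $\sum_g\mu(g)\chi(g)=0$ for every homomorphism $\chi:\Gamma\to\R$. Symmetric measures are centered. Let $X_n=X_0\xi_1\cdots\xi_n$, with independent steps $\xi_i$ of law $\mu$. Suppose that $\mu$ is centered, that $\mu(e)>0$, and that its support generates $\Gamma$ as a semigroup. Alexopoulos~\cite{Alex} proved that, for $n\ge1$,
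\be\label{gauss}
\mu^{*n}(x)\le Cn^{-D/2}e^{-c|x|^2/n},\qquad
\mu^{*n}(x)\ge cn^{-D/2}e^{-C|x|^2/n}\ \text{ if }|x|\le cn.
\ee
By the upper bound and the strong Markov property,
\be\label{max}
\P_e\Bigl(\max_{k\le n}|X_k|\ge r\Bigr)\le Ce^{-cr^2/n}.
\ee

\section{Main results}

Let $E\subset\Gamma$ and $\tau=\inf\{n\ge0:X_n\notin E\}$. Put
\[
p_n(x,y)=\P_x(X_n=y,\ \tau>n),\qquad q_n(x)=\P_x(\tau>n),\qquad q_n=q_n(e),
\]
and $G=\sum_np_n$. A function $f$ on $E$ is \emph{harmonic} if $f(x)=\sum_{y\in E}p_1(x,y)f(y)$ for all $x\in E$. We assume the following.
{\em
\begin{enumerate}
\item[(A0)] $\mu$ is finitely supported and centered, and $\mu(e)>0$.
\item[(A1)] $E$ is a subsemigroup of $\Gamma$ containing $e$.
\item[(A2)] There is a finite set $T\subset E$ generating the group $\Gamma$ such that, for each $g\in T$, the killed walk can go from $e$ to $g$ and from $g$ to $e$.
\end{enumerate}}
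Condition (A2) holds if $E$ generates $\Gamma$ and the killed walk is irreducible. Lemma~\ref{hit} gives the converse. By (A2), the support of $\mu$ generates $\Gamma$ as a semigroup, so \eqref{gauss} applies. By (A1),
\be\label{mono}
p_n(ux,uy)\ge p_n(x,y),\qquad u,x,y\in E.
\ee
This is the basic hypothesis of~\cite{IR}, where products are written in the opposite order. The reversed measure $\check\mu(g)=\mu(g^{-1})$ also satisfies our assumptions. We mark the objects associated with it by a check, so that $\check p_n(y,x)=p_n(x,y)$.

\begin{theorem}\label{th1}
Assume (A0)--(A2). For $x\in E$ write $r=1+|x|$.
\begin{enumerate}
\item[(i)] There is exactly one harmonic function $h\ge0$ with $h(e)=1$, and it is positive. If the killed walk is transient, then $G(x,y)/G(e,y)\to h(x)$ as $|y|\to\infty$ in $E$.
\item[(ii)] There are $C,\gamma>0$ such that, for all $x\in E$ and $n\ge r^2$,
\be\label{forget}
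\sum_{y\in E}\bigl|p_n(x,y)-h(x)p_n(e,y)\bigr|\le C\Bigl(\frac{r^2}n\Bigr)^{\gamma}\frac{q_n}{q_{r^2}}.
\ee
In particular, $\P_x(\tau>n)/\P_e(\tau>n)=h(x)+O(n^{-\gamma})$ for each $x$.
\item[(iii)] We have $q_{4n}\ge cq_n$ and $h(x)\le C/q_{r^2}$. For every $K\ge1$ there is $c_K>0$ such that $h(x)\ge c_K/q_{r^2}$ whenever $xB(r/K)\subset E$.
\item[(iv)] We have $p_n(e,e)\asymp n^{-D/2}q_n\check q_n$, and $p_n(x,y)/p_n(e,e)\to h(x)\check h(y)$ for all $x,y\in E$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{proof1}. By (ii), the walk conditioned on $\{\tau>n\}$ converges to the $h$-transform. Assertion (i) fails on every group of exponential growth, even for $E=\Gamma$, by a theorem of Amir and Kozma~\cite{AK}. So the growth hypothesis cannot be weakened among linear or solvable groups.

The geometric input is the following statement, proved in Section~\ref{proofthick}.

\begin{prop}\label{thick}
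Let $T$ be a finite generating set of the group $\Gamma$, not necessarily symmetric. There is $C$ such that for every $r\ge1$ one can find $u_r\in\Gamma$ for which each element of $u_rB(r)$ is a product of at most $Cr$ elements of $T$.
\end{prop}

For exact asymptotics, $E$ must have a limit shape.
{\em
\begin{enumerate}
\item[(B)] $\Gamma=\Gamma_0$. There are $\beta,C>0$ and a closed set $\C\subset\n$, invariant under all $\delta_r$, with the following property. For $r\ge1$, every point of norm at most $1$ in either of the sets $\C$ and $\delta_{1/r}E$ lies within Euclidean distance $Cr^{-\beta}$ of the other set.
\end{enumerate}}
Section~\ref{applications} verifies (B) for two large classes of semigroups. Regard the elements of $\n$ as left-invariant vector fields on $(\n,*)$, and let $(Z_t)$ be the diffusion started at $0$ with generator
\[
L=\sum_g\mu(g)\Bigl(\tfrac12\bigl(g^{(1)}\bigr)^2+g^{(2)}\Bigr).
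\]
It has stationary independent increments, and $(\delta_rZ_t)$ has the law of $(Z_{r^2t})$. Its coordinates are polynomials in iterated Brownian integrals, so $\sup_{t\le4}\|Z_t\|$ has a stretched exponential tail. Let $\C^\circ$ be the interior of $\C$, and put
\[
A_t(\zeta)=\{\zeta*Z_v\in\C\text{ for all }v\le t\},\qquad F_t(\zeta)=\P(A_t(\zeta)).
\]

\begin{theorem}\label{th2}
Assume (A0)--(A2) and (B). There are $\alpha,\check\alpha\ge0$, $\kappa,\kappa'>0$ and a probability measure $\Lambda$ on $\C$ such that, for all $x,y\in E$:
\begin{enumerate}
\item[(i)] $\P_x(\tau>n)\sim\kappa\,h(x)\,n^{-\alpha/2}$.
\item[(ii)] The law of $\delta_{1/\sqrt n}X_n$ under $\P_x(\,\cdot\mid\tau>n)$ converges weakly to $\Lambda$.
\item[(iii)] $\P_x(X_n=y,\ \tau>n)\sim\kappa'\,h(x)\check h(y)\,n^{-(\alpha+\check\alpha+D)/2}$, where $\check\alpha$ is the exponent in (i) for the reversed walk.
\end{enumerate}
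The exponent $\alpha$ depends only on $\C$ and $L$. More precisely:
\begin{enumerate}
\item[(iv)] $F_1(\delta_\rho\omega)\asymp\rho^\alpha$ as $\rho\to0$, for every $\omega\in\C^\circ\setminus\{0\}$. Suppose that $f$ is continuous on $\C$, vanishes on $\partial\C$, and is smooth and positive with $Lf=0$ in $\C^\circ$. If $f\circ\delta_r=r^{\alpha'}f$ for all $r>0$, then $\alpha=\alpha'$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{proof2}.

\section{Applications}\label{applications}

\begin{prop}\label{prB}
Let $\Gamma=\Gamma_0$. Condition (B) holds, with $\beta=1$, in each of the following cases.
\begin{enumerate}
\item[(a)] The $\delta_r$ are automorphisms for the original product, and $E=\Gamma\cap\C$ for a closed dilation-invariant semigroup $\C$ with non-empty interior.
\item[(b)] $E$ is generated by $e$ and a finite set $T$ which is \emph{pointed}: some homomorphism $\chi:\Gamma\to\R$ is positive on $T$.
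\end{enumerate}
\end{prop}

\begin{proof}
(a) Clearly $\delta_{1/r}E\subset\C$. Dilating a neighborhood of an interior point, we find a compact set $\mathcal D\subset\C$ all of whose left translates meet $\Gamma$. For $\zeta\in\C$, the set $(\delta_r\zeta)\mathcal D$ therefore meets $E$, which gives the other half of (B).

(b) Consider staircase paths $\pi$ in $\R_+^T$, which start at $0$ and increase one coordinate at a time. If $\pi$ moves by $a_1,\dots,a_m$ in the directions $g_1,\dots,g_m$, put $\Pi(\pi)=(a_1g_1^{(1)})*\dots*(a_mg_m^{(1)})$. Let $\C$ be the closure of the range of $\Pi$. The homomorphism $\chi$ is a linear function of the first component. So $\|\Pi(\pi)\|\le1$ bounds the length of $\pi$, and $\|\delta_{1/r}(g_1\cdots g_m)\|\le1$ implies $m\le Cr$.

The map $\Pi$ is a polynomial in the iterated integrals of $\pi$. By integration by parts, it is Lipschitz for the uniform norm on paths of bounded length. Any such path is, after reparametrization, within $O(1/r)$ of a staircase with steps $1/r$. For a staircase with $m\le Cr$ such steps, the Campbell--Hausdorff formula gives $\delta_{1/r}(g_1\cdots g_m)=\Pi(\pi)+O(1/r)$. Indeed, $\delta_{1/r}g_i=g_i^{(1)}/r+O(r^{-2})$, and the brackets of $\cdot_r$ and $*$ differ by $O(1/r)$. Both halves of (B) follow.
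\end{proof}

Now let $\Gamma$ be the group of upper unitriangular $d\times d$ integer matrices, $d\ge2$. It is generated by the matrices $t_i=I+e_{i,i+1}$, $1\le i<d$. A matrix is \emph{totally nonnegative} if all its minors are nonnegative.

\begin{cor}\label{cor1}
Let $\mu$ be symmetric with support $\{I,t_1^{\pm1},\dots,t_{d-1}^{\pm1}\}$, and let $E$ be the set of totally nonnegative matrices in $\Gamma$. Then the killed walk has a unique normalized positive harmonic function $h$, and
\[
\P_x(\tau>n)\sim\kappa\,h(x)\,n^{-(d^3-d)/12},\qquad
p_n(x,y)\sim\kappa'\,h(x)h(y)\,n^{-(d^3-d)/4}.
\]
\end{cor}

\begin{proof}
Take for $V_j$ the $j$-th superdiagonal. Then $\delta_r$ is conjugation by a positive diagonal matrix, and $D=\sum_jj(d-j)=(d^3-d)/6$. The set $\C$ of real totally nonnegative unitriangular matrices is closed and dilation-invariant. It is a semigroup by the Cauchy--Binet formula.

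For $1\le k<d$, let $\Delta_k$ be the minor formed by the first $k$ rows and the last $k$ columns. It is classical that $\C$ contains matrices with all $\Delta_k>0$, and that for these every minor not identically zero on the group is positive~\cite{Lusztig,Pinkus}. Such matrices lie in $\C^\circ$. Conversely, $\Delta_k$ is non-constant and affine in each entry. It therefore has no local minimum, and it is positive on $\C^\circ$. Thus $f=\Delta_1\cdots\Delta_{d-1}$ is positive on $\C^\circ$ and zero on $\partial\C$. Conditions (A0)--(A2) hold with $T=\{t_i\}$, and (B) holds by Proposition~\ref{prB}(a).

Here $L=\sum_i\mu(t_i)Y_i^2$, where $Y_i$ generates right multiplication by $I+ae_{i,i+1}$. This operation adds $a$ times column $i$ to column $i+1$. It changes $\Delta_{d-i}$ by a linear function of $a$ and leaves the other $\Delta_k$ unchanged. Hence $Y_i^2f=0$ for every $i$, and $Lf=0$. The minor $\Delta_k$ is homogeneous of degree $k(d-k)$, so $f$ has degree $D$. Theorem~\ref{th2} applies with $\alpha=\check\alpha=D$.
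\end{proof}

\noindent{\bf Example.} For $d=3$, the entries $(x,y)$ next to the diagonal perform a lazy nearest neighbor walk in $\Z^2$. The matrix lies in $E$ when $x$, $y$ and the two areas $\int x\,dy$ and $\int y\,dx$ swept by the path are all nonnegative. This holds up to time $n$ with probability $\sim\kappa n^{-2}$. For all $d\ge3$ the exit time is integrable, so $h$ is not the renewal function of~\cite{IR}.

\section{Proof of Theorem~\ref{th1}}\label{proof1}

\subsection{Preliminary results}
Take $T$ from (A2) and $u_r$ from Proposition~\ref{thick}. Then $u_rB(r)\subset E$ and $|u_r|\le Cr$. Products of elements of $T$ communicate with $e$, by \eqref{mono}. Such products meet every coset of $\Gamma_0$, because a generating subsemigroup of a finite group is the whole group. Let $\Sigma$ be a finite set of such products meeting every coset.

Any $b\in\Gamma$ equals $b_0w$ with $b_0\in\Gamma_0$ and $w\in\Sigma$. Since $yb=(yb_0y^{-1})yw$, inequality \eqref{conj} gives
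\be\label{shift}
yB(\rho)\subset B\bigl(C\rho^\theta(\rho+|y|)^{1-\theta}\bigr)E,\qquad y\in E,\ \rho\ge1.
\ee

\begin{lemma}\label{layer}
For $1\le\rho\le R$, at most $C(\rho/R)^\theta R^D$ points $y\in E\cap B(R)$ satisfy $yB(\rho)\not\subset E$.
\end{lemma}

\begin{proof}
Let $r=C'\rho^\theta R^{1-\theta}$ with $C'$ large, and put $u=u_r$. We may assume $|u|\le R$, since otherwise the bound follows from \eqref{BG}. If $y=uy'$ with $y'\in E$ and $|y|\le R$, then $yB(\rho)\subset uB(r)E\subset E$ by \eqref{shift}. So the points to be counted lie in $S=(E\setminus uE)\cap B(R)$. The sets $u^jS\subset u^jE\setminus u^{j+1}E$ are disjoint, and they lie in $B(2R)$ for $0\le j\le cR/r$. Hence $\#S\le C(r/R)R^D$.
\end{proof}

Define the set of deep points at scale $R$ by
\[
\Omega_K(R)=\{x\in B(KR):\ xB(R/K)\subset E\}.
\]

\begin{lemma}\label{bulk}
For each $K\ge1$ there is $c_K>0$ such that, for all sufficiently large $R$,
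\[
p_n(x,y)\ge c_KR^{-D},\qquad x,y\in\Omega_K(R),\quad R^2/K\le n\le KR^2.
\]
\end{lemma}

\begin{proof}
We first join $x$ to $y$ by a corridor. This is a sequence of at most $K'R$ points $z$, with steps of bounded length, such that $zB(R/K')\subset E$. Here $K'$ depends only on $K$.

Choose $w\in\Sigma$ with $x^{-1}yw\in\Gamma_0$, and let $v=u_{JR}$. By \eqref{conj}, the distance from $xv$ to $ywv$ is at most $C(KR)^\theta(JR)^{1-\theta}$ when $J\ge K$. This is less than $JR/2$ for a suitable $J=J(K)$. Since $xvB(JR)\subset E$, a geodesic between these two points is a corridor.

Write $v$ as a product of $O(R)$ elements of $T$. For each partial product $g$, \eqref{shift} gives $xgB(R/K')\subset xB(R/K)E\subset E$ if $K'$ is large. So the points $xg$ form a corridor from $x$ to $xv$. In the same way there is a corridor from $y$ to $ywv$. We concatenate the three.

Next, there is a constant $A$ such that, for large $m$,
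\be\label{local}
p_m(z,z')\ge cm^{-D/2}\quad\text{if}\quad zB(A\sqrt m)\subset E,\quad|z^{-1}z'|\le\sqrt m.
\ee
Indeed, by the strong Markov property at $\tau$, the paths from $z$ to $z'$ that leave $E$ contribute at most
$\sup\{\mu^{*k}(g):k\le m,\ |g|\ge(A-1)\sqrt m\}$.
By \eqref{gauss}, this is less than half of $\mu^{*m}(z^{-1}z')$ for large $A$.

Split $n$ into $J'$ nearly equal parts $m$, and mark $J'+1$ nearly equally spaced points on the corridor. Their spacing is $O(R/J')$, while $\sqrt m\asymp R/\sqrt{J'}$. So for large $J'=J'(K)$ the spacing is less than $\sqrt m/4$, and $(A+1)\sqrt m\le R/K'$. Apply \eqref{local} and sum over intermediate positions in the balls of radius $\sqrt m/4$ around the marked points.
\end{proof}

Put $o_k=u_{2^{k+1}}$ and $O_k=o_kB(2^k)$. Let $P_k$ be the kernel $p_{3\cdot4^k}$, which leads from time $4^k$ to time $4^{k+1}$. For a fixed $K_0$, the sets $O_{k-1},O_k,O_{k+1}$ lie in $\Omega_{K_0}(2^k)$. By Lemma~\ref{bulk}, there are $c_0\in(0,1)$ and $k_0$ such that
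\be\label{c0}
P_k(x,O_{k\pm1})\ge c_0,\qquad x\in O_k,\quad k\ge k_0.
\ee

\begin{lemma}\label{hit}
The killed walk is irreducible. There are $a_0,C$ such that every harmonic function $f\ge0$ satisfies $f(y)\le Cf(e)(1+|y|)^{a_0}$.
\end{lemma}

\begin{proof}
Let $Q(x,y)$ be the probability of reaching $y$ from $x$ before $\tau$. The finitely many points of $O_{k_0}$ communicate with $e$. By \eqref{c0} and Lemma~\ref{bulk}, both $Q(e,o_k)$ and $Q(o_k,e)$ are at least $c\,c_0^k2^{-kD}$ for $k\ge k_0$.

Let $y\in E$ and $|y|\le2^k$. Then $yo_k\in\Omega_K(2^k)$ for a fixed $K$. By Lemma~\ref{bulk} and \eqref{mono}, for large $k$,
\[
Q(e,y)\ge Q(e,o_k)\,Q(o_k,yo_k)\,Q(yo_k,y)\ge c\,2^{-kD}Q(e,o_k)Q(o_k,e)\ge c\,2^{-a_0k}.
\]
The same bound holds for $Q(y,e)$. Finally, $f(e)\ge Q(e,y)f(y)$ by optional stopping.
\end{proof}

Now fix $\eps>0$ and $a\ge\max(a_0,1)$ such that
\[
\eps\le c_0/4,\qquad \eps<2^{-a_0},\qquad 2^{1-a}\le\eps,
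\]
and put $W_k(y)=1+(|y|/2^k)^a$. By \eqref{max},
\be\label{C1}
P_kW_{k+1}\le C_1W_k.
\ee

\begin{lemma}\label{lyap}
There is $K$ such that, with $\Omega_k=\Omega_K(2^k)$ and for all large $k$,
\[
P_k\bigl(W_{k+1}\mathbf 1_{E\setminus\Omega_{k+1}}\bigr)\le\eps W_k.
\]
\end{lemma}

\begin{proof}
Let $R=2^k$ and $X=X_{3R^2}$, and start the walk at $y$. The variable $Y=|y^{-1}X|/R$ has moments bounded uniformly in $k$, and
\[
W_{k+1}(X)\le1+2^{-a}(|y|/R+Y)^a.
\]
Hence there is $J$ such that $\E_yW_{k+1}(X)\le2^{1-a}W_k(y)$ whenever $|y|\ge JR$.

For $|y|\le JR$, the Cauchy--Schwarz inequality bounds the left side of the claim by $C\,\P_y(X\in E\setminus\Omega_{k+1})^{1/2}$. Let $2\le J'\le K\le R$. By \eqref{gauss} and Lemma~\ref{layer}, this probability is at most $\P_y(|X|>J'R)+C(J')K^{-\theta}$. Choose $J'$ large, and then $K$ large.
\end{proof}

Let $\nu_k=p_{4^k}(e,\cdot)$ and $g_k=\nu_k(O_k)$. For large $k$ we have $g_k>0$, since $o_k$ can be reached in $O(2^k)$ steps and $\mu(e)>0$. The next lemma shows that a surviving walk is deep inside $E$ with probability bounded below.

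\begin{lemma}\label{sep}
There is $M$ such that $\nu_k(W_k)\le Mg_k$ for all large $k$. Consequently $q_{4^k}\asymp g_k$ and $q_{4n}\ge cq_n$.
\end{lemma}

\begin{proof}
Put $m_k=\nu_k(W_k)$. By Lemmas~\ref{lyap} and~\ref{bulk},
\[
m_{k+1}\le\eps m_k+C\nu_{k+1}(\Omega_{k+1})\le\eps m_k+Cg_{k+2}.
\]
Since $g_{k+2}\ge c_0g_{k+1}$, we get $m_{k+1}/g_{k+2}\le\frac14m_k/g_{k+1}+C$. So $m_k/g_{k+1}$ is bounded, and $m_{k+1}\le C_1m_k\le Mg_{k+1}$. The last assertion follows from $g_k\le q_{4^k}\le m_k$, from \eqref{c0}, and from the monotonicity of $q_n$.
\end{proof}

For $\eta\in(0,1)$, let $\K_k$ be the set of finitely supported signed measures $\sigma$ on $E$ whose negative part satisfies
\[
\sigma^-(W_k)\le\eta\,\sigma(O_k).
\]
This set contains all finitely supported positive measures.

\begin{lemma}\label{cone}
If $\eta$ is small enough, the following holds for all large $k$. For $\sigma\in\K_k$ and $\sigma'=\sigma P_k$,
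\[
\sigma'(O_{k+1})\ge\frac{c_0}2\sigma(O_k),\qquad
(\sigma')^-(W_{k+1})\le\eps\,\sigma^-(W_k)\le\frac\eta2\,\sigma'(O_{k+1}).
\]
In particular $\sigma'\in\K_{k+1}$.
\end{lemma}

\begin{proof}
By \eqref{c0}, $\sigma'(O_{k+1})\ge c_0\sigma(O_k)-\sigma^-(E)\ge(c_0-\eta)\sigma(O_k)$. For $z\in\Omega_{k+1}$, Lemma~\ref{bulk} and \eqref{gauss} give
\[
\sigma'(z)\ge2^{-kD}\bigl(c\,\sigma(O_k)-C\sigma^-(E)\bigr),
\]
which is nonnegative if $\eta$ is small. So $(\sigma')^-$ vanishes on $\Omega_{k+1}$. It is everywhere at most $\sigma^-P_k$, and Lemma~\ref{lyap} yields $(\sigma')^-(W_{k+1})\le\eps\sigma^-(W_k)$. The last inequality follows from $\eps\le c_0/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}
Fix $\eta$, and fix $k_1$ such that the preceding lemmas apply for $k\ge k_1$. Given $x\in E$, let $k\ge k_1$ be minimal with $2^k\ge r=1+|x|$, and put $\lambda_j=p_{4^j}(x,\cdot)$. We construct nested intervals $[h_j^-,h_j^+]$, $j\ge k$, such that
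\be\label{nested}
\lambda_j-h_j^-\nu_j\in\K_j,\qquad h_j^+\nu_j-\lambda_j\in\K_j.
\ee
Since $\lambda_k(W_k)\le C$, we can start with $h_k^-=0$ and $h_k^+=C'/g_k$, where $C'$ does not depend on $x$.

Suppose that \eqref{nested} holds, and let $\ell_j=h_j^+-h_j^-$. The two measures in \eqref{nested} add up to $\ell_j\nu_j$. So one of them, say $\sigma$, satisfies $\sigma(O_j)\ge\ell_jg_j/2$. Put $\sigma'=\sigma P_j$ and $b=\sigma'(O_{j+1})$, so that $b\ge c_0\ell_jg_j/4$. Let $\vartheta=\eta c_0/(16C_1M)$. By \eqref{C1} and Lemma~\ref{sep},
\[
\vartheta\ell_j\,\nu_{j+1}(W_{j+1})\le\eta b/4.
\]
By Lemma~\ref{cone}, the measure $\sigma''=\sigma'-\vartheta\ell_j\nu_{j+1}$ then satisfies $(\sigma'')^-(W_{j+1})\le3\eta b/4$ and $\sigma''(O_{j+1})\ge3b/4$. Thus $\sigma''\in\K_{j+1}$. We may therefore move the corresponding endpoint inward by $\vartheta\ell_j$ and keep the other endpoint. This gives $\ell_j=C'(1-\vartheta)^{j-k}/g_k$. Let $h(x)$ be the common point of the intervals.

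\smallskip
\emph{Proof of (ii).} Both measures in \eqref{nested} give $O_j$ a mass between $0$ and $\ell_jg_j$. So their negative parts have mass at most $\eta\ell_jg_j$. It follows that $\lambda_j-h(x)\nu_j$ has total variation at most $C\ell_jg_j$. The killed kernel does not increase total variation, and $g_j\asymp q_n$ for $4^j\le n<4^{j+1}$. This proves \eqref{forget} for $n\ge4^k$. Moreover $h(x)\le h_k^+\le C/q_{r^2}$. For $r^2\le n<4^k$, the left side of \eqref{forget} is therefore bounded, and the right side is bounded below.

\smallskip
\emph{Proof of (i).} We have $h(x)=\lim q_n(x)/q_n$, so $h(e)=1$. From $q_{n+1}(x)=\sum_yp_1(x,y)q_n(y)$ we see that $q_{n+1}/q_n$ has a limit $\lambda\le1$, and that $\sum_yp_1(x,y)h(y)=\lambda h(x)$. The bound $q_{4n}\ge cq_n$ forces $\lambda=1$. Thus $h$ is harmonic, and it is positive by irreducibility.

Let $f\ge0$ be any harmonic function. We claim that
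\be\label{pos}
\sigma(f)\ge0\qquad\text{for all }\sigma\in\K_j,\ j\ge k_1.
\ee
Indeed, $f\le C2^{a_0i}W_i$ for every $i$, by Lemma~\ref{hit}. Put $\sigma_i=\sigma P_j\cdots P_{i-1}$. By Lemma~\ref{cone},
\[
\sigma(f)=\sigma_i(f)\ge-C2^{a_0i}\sigma_i^-(W_i)\ge-C2^{a_0i}\eps^{i-j}\sigma^-(W_j).
\]
The right side tends to $0$ as $i\to\infty$, which proves \eqref{pos}.

Applied to \eqref{nested}, this gives $h_j^-f(e)\le f(x)\le h_j^+f(e)$. Hence $f=f(e)h$. In the transient case, the functions $G(\cdot,y)/G(e,y)$ are pointwise bounded by irreducibility. Their limit points as $|y|\to\infty$ are harmonic because the steps are bounded, so they all equal $h$.

\smallskip
\emph{Proof of (iii).} Only the lower bound on $h$ remains. Suppose $xB(r/K)\subset E$. Apart from finitely many $x$, Lemma~\ref{bulk} gives $\lambda_k(O_k)\ge c_K$. By Lemma~\ref{sep}, $\lambda_k-(c_K'/g_k)\nu_k\in\K_k$ for a small $c'_K>0$. Now apply \eqref{pos} with $f=h$.

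\smallskip
\emph{Proof of (iv).} For large $n$, choose $m=4^j$ with $n/16<m\le n/4$, and write
\be\label{three}
p_n(x,y)=\sum_{z,z'}p_m(x,z)\,p_{n-2m}(z,z')\,\check p_m(y,z').
\ee
The middle factor is at most $Cn^{-D/2}$, and it is at least $cn^{-D/2}$ on $O_j\times O_j$. Lemma~\ref{sep}, applied to both walks, gives $p_n(e,e)\asymp n^{-D/2}q_n\check q_n$. Applying \eqref{forget} to the outer factors, we get
\[
p_n(x,y)-h(x)\check h(y)p_n(e,e)=o(n^{-D/2}q_n\check q_n).
\]
This completes the proof. \qed

\section{Proof of Theorem~\ref{th2}}\label{proof2}

\subsection{Preliminary results}
Since $\Gamma$ is cocompact, for $\zeta$ in a bounded set and $r\ge1$ we can choose $[\zeta]_r\in\Gamma$ with $\delta_{1/r}[\zeta]_r=\zeta+O(1/r)$. By scaling, (B) holds for points of norm at most $J\ge1$ with the error $CJ^sr^{-\beta}$.

\begin{lemma}\label{limit}
\begin{enumerate}
\item[(a)] $\C$ is a semigroup for $*$.
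\item[(b)] If $z_iB(r_i)\subset E$, $r_i\to\infty$ and $\delta_{1/r_i}z_i\to\zeta$, then $\zeta\in\C^\circ$. In particular $\C^\circ\ne\emptyset$.
\item[(c)] If $\mathcal O\subset\C^\circ$ is compact, then $\Gamma\cap\delta_r\mathcal O\subset E$ for all large $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (a) follows from (A1) and (B). For (b), if $b$ is close to $0$ then $[b]_{r_i}\in B(r_i)$ for large $i$, by \eqref{BG}. So $\zeta*b\in\C$. The last claim of (b) follows by taking $z_i=u_{r_i}$ along a subsequence.

For (c), fix $\rho>0$ so small that $\delta_{1/r}(u_{\rho r}^{-1}g)\in\C$ for all $g\in\Gamma\cap\delta_r\mathcal O$ and all large $r$. By (B) and \eqref{BG}, $u_{\rho r}^{-1}g=by$ with $y\in E$ and $|b|=o(r)$, uniformly in $g$. Hence $g=(u_{\rho r}b)y\in E$.
\end{proof}

We also need an invariance principle with a rate. It is proved in Section~\ref{proofcoupling}.

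\begin{prop}\label{coupling}
There is $c>0$ such that, for every $n$, the walk started at $e$ can be coupled with $Z$ so that
\[
\P\Bigl(\sup_{t\le4}\|\delta_{1/\sqrt n}X_{\lfloor nt\rfloor}-Z_t\|>n^{-c}\Bigr)\le Cn^{-c}.
\]
\end{prop}

Fix $\omega\in\C^\circ\setminus\{0\}$.

\begin{lemma}\label{sandwich}
There is $b>0$ such that the following holds for large $n$, with $\omega_n=\delta_{n^{-b}}\omega$. Let $n\le m\le4n$ and $\|\zeta\|\le1$. The walk started at $[\zeta]_{\sqrt m}$ can be coupled with $Z$ so that, outside an event of probability $Cn^{-b}$, we have $\|\delta_{1/\sqrt m}X_m-\zeta*Z_1\|\le n^{-b}$ and
\[
A_t(\omega_n^{-1}*\zeta)\subset\{\tau>mt\}\subset A_t(\omega_n*\zeta),\qquad t\le4.
\]
\end{lemma}

\begin{proof}
Put $r=\sqrt m$. We use Proposition~\ref{coupling}, and we discard the event, of probability $O(1/n)$, that $\sup_{t\le4}\|Z_t\|$ exceeds a suitable power of $\log n$. All the products involved are polynomial, so they multiply errors only by powers of $\log n$. We write $\approx$ for equality up to $O(n^{-c})$, where $c>0$ does not depend on $b$. For $v\le4$, the points $y=X_{\lfloor mv\rfloor}$ and $z=\zeta*Z_v$ satisfy $\delta_{1/r}y\approx z$.

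Suppose that $y\in E$. By (B), $z=z''*z'$ with $z'\in\C$ and $z''\approx0$. If $b$ is small, then $\delta_{n^b}z''\to0$. So $\omega_n*z''=\delta_{n^{-b}}(\omega*\delta_{n^b}z'')\in\C$, and $\omega_n*z\in\C$. This gives the second inclusion.

Suppose that $\omega_n^{-1}*z\in\C$. By (B), there is $y'\in E$ with $\delta_{1/r}y'\approx\omega_n^{-1}*z$. Then $y=gy'$ with $\delta_{1/r}g\approx\omega_n$. If $b$ is small, then $\delta_{n^b/r}\,g\to\omega$. So $g\in E$ by Lemma~\ref{limit}(c), and $y\in E$. This gives the first inclusion.
\end{proof}

Finally we record a consequence of Theorem~\ref{th1}. Suppose that $\rho$ is small, that $R=\rho\sqrt m$ is large, and that $x\in\Gamma$ has $\delta_{1/R}x$ in a small fixed neighborhood of $\omega$. Then $|x|\asymp R$. By Lemma~\ref{limit}(c), $xB(R/K)\subset E$ for a fixed $K$. Theorem~\ref{th1}(ii) and (iii) give, for some constant $a_1$,
\be\label{use}
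\begin{gathered}
q_m(x)\asymp q_m/q_{\lfloor\rho^2m\rfloor}\ge c\rho^{a_1},\\
\bigl\|\P_x(X_m\in\cdot\mid\tau>m)-\P_e(X_m\in\cdot\mid\tau>m)\bigr\|_{TV}\le C\rho^{2\gamma}.
\end{gathered}
\ee

\subsection{Proof of Theorem~\ref{th2}}
By Theorem~\ref{th1}, it suffices to prove (i)--(iii) for $x=y=e$.

\smallskip
\emph{Proof of (i) and (ii).} Fix $t\in[1,4]$. Let $J=\lfloor n^{b/2}\rfloor$ and $\rho=n^{-b'}$, where $b'>0$ is so small that $sb'<b/2$ and $a_1b'\le b/4$. Define
\[
\zeta_0=\delta_\rho\omega,\qquad\zeta_{j+1}=\omega_n*\zeta_j,\qquad0\le j<J.
\]
The $j$-th power of $\omega_n$ is $j\omega_n=O(n^{-b/2})$. So $\delta_{1/\rho}\zeta_j\to\omega$, uniformly in $j$.

The events $A_v(\zeta_j)$ increase with $j$, because $\C$ is a semigroup. Hence there is $j$, $1\le j<J$, such that
\[
(F_1+F_t)(\zeta_{j+1})-(F_1+F_t)(\zeta_{j-1})\le C/J.
\]
Put $\zeta=\zeta_j$. For $n\le m\le4n$, start the walk at $x=[\zeta]_{\sqrt m}$. By Lemma~\ref{sandwich}, for $v\in\{1,t\}$ the events $\{\tau>mv\}$ and $A_v(\zeta)$ differ by an event of probability $O(n^{-b/2})$. By \eqref{use}, $q_m(x)\ge cn^{-b/4}$.

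We may therefore pass to conditional probabilities, and then replace $x$ by $e$ using \eqref{use} and the Markov property at time $m$. For some $c>0$ we obtain
\begin{align*}
q_{\lfloor tm\rfloor}/q_m&=F_t(\zeta)/F_1(\zeta)+O(n^{-c}),\\
\E_e\bigl(\phi(\delta_{1/\sqrt m}X_m)\mid\tau>m\bigr)&=\E\bigl(\phi(\zeta*Z_1)\mid A_1(\zeta)\bigr)+O(n^{-c}).
\end{align*}
The second estimate is uniform over $1$-Lipschitz functions $\phi$ with $|\phi|\le1$.

The main terms on the right do not depend on $m\in[n,4n]$. Summing over $n=4^k$, we see that both left sides converge as $m\to\infty$, with error $O(m^{-c})$. The bounded Lipschitz metric on probability measures is complete, so (ii) follows. The limit is carried by $\C$ because of (B).

The monotone sequence $q_n$ is regularly varying, by Karamata's characterization theorem and the bound $q_{4n}\ge cq_n$. Let $-\alpha/2$ be its index. Then $q_{4n}/q_n=2^{-\alpha}+O(n^{-c})$. So $2^{k\alpha}q_{4^k}$ converges to some $\kappa\in(0,\infty)$. By the uniform convergence theorem for regularly varying functions, $n^{\alpha/2}q_n\to\kappa$. This proves (i).

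\smallskip
\emph{Proof of (iii).} For the unrestricted walk there is a bounded continuous function $\varphi$ such that
\be\label{llt}
\sup_{g\in\Gamma}\bigl|\ell^{D/2}\mu^{*\ell}(g)-\varphi(\delta_{1/\sqrt\ell}\,g)\bigr|\to0,\qquad\ell\to\infty.
\ee
This is the local limit theorem of~\cite{Alex}. It can also be seen as follows. By \eqref{forget} with $E=\Gamma$ and by \eqref{gauss},
\[
\ell^{D/2}|\mu^{*\ell}(x^{-1}g)-\mu^{*\ell}(g)|\le C\bigl((1+|x|)^2/\ell\bigr)^\gamma.
\]
So the rescaled densities are asymptotically equicontinuous on compact sets. They are uniformly small at infinity by \eqref{gauss}, and Proposition~\ref{coupling} identifies their limit.

Fix a small $\rho>0$. Use \eqref{three} with $x=y=e$ and with $m$ chosen so that $\ell=n-2m\sim\rho n$. By \eqref{gauss} and the Markov property at time $\lfloor m/2\rfloor$, we have $\check p_m(e,z')\le C\check q_nn^{-D/2}$. So replacing $p_\ell(z,z')$ by $\mu^{*\ell}(z^{-1}z')$ changes the sum by at most
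\[
C\check q_nn^{-D/2}\sum_zp_m(e,z)\P_z(\tau\le\ell)=C\check q_nn^{-D/2}(q_m-q_{m+\ell}).
\]
By (i), this is at most $C(\rho+o(1))q_n\check q_nn^{-D/2}$. The modified sum, divided by $q_n\check q_nn^{-D/2}$, converges by \eqref{llt} and by (i) and (ii) for both walks. Since $\rho$ is arbitrary, $n^{D/2}p_n(e,e)/(q_n\check q_n)$ converges. Its limit is positive by Theorem~\ref{th1}(iv).

\smallskip
\emph{Proof of (iv).} Fix a small $\rho$ and let $\zeta=\delta_\rho\omega$. Apply Lemma~\ref{sandwich} with $m=n$ at the two points $\omega_n^{\pm1}*\zeta$, and let $n\to\infty$. By \eqref{use} and (i), we obtain $F_1(\zeta)\asymp\rho^\alpha$. For a Lipschitz function $\phi$ with $0\le\phi\le1$, the same argument and (ii) give
\be\label{lower}
\E\bigl(\phi(\zeta*Z_1);A_1(\zeta)\bigr)\ge c\rho^\alpha\bigl(\Lambda(\phi)-C\rho^{2\gamma}\bigr).
\ee
Lemmas~\ref{sep} and~\ref{limit}(b) show that $\Lambda(\C^\circ)>0$. So we can take $\phi$ with compact support in $\C^\circ$ and $\Lambda(\phi)>0$.

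Let $f$ be as in the statement. It has polynomial growth, so optional stopping gives
\[
f(z)=\E\bigl(f(z*Z_1);\ z*Z_v\in\C^\circ\text{ for all }v\le1\bigr),\qquad z\in\C^\circ.
\]
Take $z=\zeta$. H\"older's inequality yields $\rho^{\alpha'}f(\omega)\le C_\lambda F_1(\zeta)^\lambda$ for every $\lambda<1$. Hence $\alpha'\ge\alpha$.

Now take $z=\zeta*\zeta$. Since $\C^\circ*\C\subset\C^\circ$, the path $z*Z_v$ stays in $\C^\circ$ on the event $A_1(\zeta)$. For small $\rho$ we have $f(\zeta*z')\ge c\,\phi(z')$ for all $z'\in\C$. So \eqref{lower} gives $\rho^{\alpha'}f(\omega*\omega)\ge c\rho^\alpha$. Hence $\alpha'\le\alpha$. \qed

\section{Proof of Proposition~\ref{thick}}\label{proofthick}

Call an element \emph{positive of length $\ell$} if it is a product of at most $\ell$ elements of $T$.

We first prove the statement for a finitely generated nilpotent group $H$, possibly with torsion, by induction on its class $s$. The trivial group starts the induction. Let $H_s$ be the last non-trivial term of the lower central series. It is central, and it is generated by the finitely many left-normed commutators $z_i=[t_1,\dots,t_s]$ with entries in $T$. Here $[x,y]=x^{-1}y^{-1}xy$. By~\cite{Bass}, each element of $H_s\cap B(r)$ has the form $\prod_iz_i^{m_i}$ with $|m_i|\le Cr^s$.

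Say that $z\in H_s$ has \emph{cost at most $\ell$} if there is $v$ such that both $v$ and $vz$ are positive of length $\ell$. Cost is unchanged by inversion. It is subadditive, because $H_s$ is central.

\smallskip
\emph{Step 1: the cost of $z_i^{k^s}$ is $O(k)$.} For $s=1$ this is clear. For $s\ge2$, put $y=[t_1^k,\dots,t_{s-1}^k]$. Then $|y|\le Ck$, and $[y,t_s^k]=z_i^{k^s}$ by multilinearity. The induction hypothesis for $H/H_s$ provides positive elements $w,w'$ of length $O(k)$ with $w'\in wyH_s$. For every $x\in H$,
\[
w'xw=wxw'\,[y,xw].
\]
Taking $x=t_s^k$ and $x=e$, we see that $[y,t_s^kw]$ and $[y,w]$ have cost $O(k)$. The map $g\mapsto[y,g]$ is a homomorphism into $H_s$. So $[y,t_s^k]$ also has cost $O(k)$.

\smallskip
\emph{Step 2: a common multiplier for $H_s\cap B(r)$.} For each $i$, each sign, and each $0\le j\le\log_2r+C$, Step~1 gives an element $v$ such that $v$ and $vz_i^{\pm2^{js}}$ are positive of length $O(2^j)$. Let $v^*$ be the product of $2^s$ copies of each of these elements $v$.

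Given $z=\prod_iz_i^{m_i}\in H_s\cap B(r)$, expand each $|m_i|$ in base $2^s$. According to the digits, replace some of the factors $v$ by $vz_i^{\pm2^{js}}$. This shows that $v^*z$ is positive of length $O(\sum_j2^j)=O(r)$.

\smallskip
\emph{Step 3: the inductive step.} By the induction hypothesis, there is $u'$ with $|u'|\le Cr$ such that each $b\in B(r)$ satisfies $u'b=wz$, with $w$ positive of length $O(r)$ and $z\in H_s$. Then $|z|\le C'r$. Take $v^*$ from Step~2 for the radius $C'r$. The element $v^*u'b=(v^*z)w$ is positive of length $O(r)$. So $u_r=v^*u'$ has the required property.

\smallskip
Now consider $\Gamma$. Let $\Sigma\ni e$ be a set of positive coset representatives for $\Gamma_0$. For $w\in\Sigma$, choose a positive $\bar w$ with $w\bar w\in\Gamma_0$. The group $\Gamma_0$ is generated by the Schreier elements $wtw_1^{-1}$, where $w\in\Sigma$, $t\in T$ and $w_1\in\Sigma$ represents $wt$. Since
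\[
wtw_1^{-1}=(wt\bar w_1)(w_1\bar w_1)^{-1},
\]
the group $\Gamma_0$ is generated by finitely many positive elements. Apply the nilpotent case to this generating set. Every element of $B(r)$ equals $b_0w$, with $w\in\Sigma$ and with $b_0$ of length $O(r)$ in $\Gamma_0$. The proposition follows. \qed

\section{Proof of Proposition~\ref{coupling}}\label{proofcoupling}

We use Lindeberg's method. See~\cite{BB} for Berry--Esseen bounds on nilpotent groups in greater generality.

Let $\ell\ge1$ and $r=\sqrt\ell$, and let $f$ have bounded derivatives up to order four. Put $f_k(x)=\E f(x*Z_{1-k/\ell})$. The derivatives of $f_k$ up to order four are bounded by $N(x)=C\|f\|_{C^4}(1+\|x\|)^C$. By It\^o's formula,
\[
f_k(x)=f_{k+1}(x)+\ell^{-1}Lf_{k+1}(x)+O(\ell^{-2}N(x)),
\]
after enlarging the constants in $N$.

A step $\xi$ of the walk satisfies $\delta_{1/r}\xi=\xi^{(1)}/r+\xi^{(2)}/r^2+O(r^{-3})$, and $\E\xi^{(1)}=0$ by (A0). The coefficients of the left-invariant vector fields of $\cdot_r$ and $*$ differ by $1/r$ times polynomials of bounded size. Taylor's formula therefore gives
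\[
\E f_{k+1}(x\cdot_r\delta_{1/r}\xi)=f_{k+1}(x)+\ell^{-1}Lf_{k+1}(x)+O(r^{-3}N(x)).
\]
Take $x=\delta_{1/r}X_k$, whose moments are bounded by \eqref{BG} and \eqref{max}, and sum over $k<\ell$. We get
\[
|\E f(\delta_{1/r}X_\ell)-\E f(Z_1)|\le C\|f\|_{C^4}\,\ell^{-1/2}.
\]
Smoothing indicator functions at scale $\ell^{-1/10}$ shows that the Prokhorov distance between these two laws is $O(\ell^{-1/10})$. By Strassen's theorem~\cite{Strassen}, $\delta_{1/r}X_\ell$ and $Z_1$ can be coupled to lie within $C\ell^{-1/10}$ of each other, outside an event of probability $C\ell^{-1/10}$.

Now let $\ell=\lfloor n^{1-b}\rfloor$ for a small $b>0$. Cut time into $m=\lceil4n/\ell\rceil$ blocks of length $\ell$ for the walk, and of length $\ell/n$ for $Z$. Couple the rescaled increments over the blocks independently, as above. Then fill in each block according to the conditional laws.

Outside an event of probability $O(m\ell^{-1/10})$, two things hold. First, all the couplings succeed. Second, all the rescaled block paths, and the two whole rescaled paths, have norm at most a power of $\log n$.

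By the Campbell--Hausdorff formula, a $\cdot_r$-product of at most $m$ factors is a polynomial of bounded degree in the factors and in $1/r$. The sum of the absolute values of its coefficients is $O(m^s)$. So at the ends of the blocks the two paths differ by at most $Cm^s\ell^{-1/10}(\log n)^C$. This remains true after applying the contraction $\delta_{\sqrt{\ell/n}}$.

Within a block, each path at scale $\sqrt n$ moves by at most $C(\ell/n)^{1/2}(\log n)^C$. For small $b$, all these quantities are bounded by a negative power of $n$. \qed

\end{document}
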